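\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\ag}{\widehat{\mathfrak{g}}}
\newcommand{\ah}{\widehat{\mathfrak{h}}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\lam}{\lambda}
\newcommand{\che}{^{\vee}}
\newcommand{\isomap}{\xrightarrow{\ \sim\ }}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Wh}{Wh}
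\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Co}[Th]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Th]{Remark}
\renewcommand{\theenumi}{\roman{enumi}}

\title{Embeddings of Verma modules over $W$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of de Vos and van Driel on the embeddings of Verma modules over the $W$-algebra $\WW^k(\g,f)$, at every non-critical level, for every nilpotent element $f$ that is principal in a Levi or pseudo-Levi subalgebra. This includes all nilpotent elements in type $A$. As applications we extend the Feigin--Fuchs duality to these $W$-algebras and show that the submodule lattices of their Verma modules depend only on Coxeter group data.
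\end{abstract}

\maketitle

\section{Introduction}
The $W$-algebra $\WW=\WW^k(\g,f)$ is the vertex algebra attached to a simple Lie algebra $\g$, a nilpotent element $f\in\g$ and a level $k$ by the quantized Drinfeld--Sokolov reduction \cite{FF90,KRW03}. A basic problem in its representation theory is to find the singular vectors in Verma modules, that is, to determine the spaces
\[
\Hom_{\WW}(\bM(\lam),\bM(\mu)).
\]
For the affine Kac--Moody algebra $\ag$, which is the case $f=0$, the embeddings of Verma modules were found by Kac and Kazhdan \cite{KK79}. For the Virasoro algebra the problem was solved by Feigin and Fuchs \cite{FF84}. De Vos and van Driel \cite{dVvD96} conjectured that for $W$-algebras the answer is governed by double cosets in an integral Weyl group of $\ag$: the Bruhat ordering should give the embeddings, and the Kazhdan--Lusztig polynomials the multiplicities. The irreducible characters were determined by Arakawa for minimal and principal $f$ \cite{Ara05,Ara07}, and for ordinary representations in type $A$ \cite{Ara11}. The statement on embeddings was proved for principal $f$ by Dhillon \cite{Dhi21}, who constructed a semi-infinite cohomology of principal $W$-algebras; see also \cite{DR23}. To our knowledge it has remained open for the other $W$-algebras.

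In this paper we treat all $f$ which are principal in the reductive subalgebra $\fl$ attached to a proper subset $J$ of the affine Dynkin diagram. These are the nilpotent elements that are principal in a Levi or pseudo-Levi subalgebra of $\g$; in the pseudo-Levi case the modules are in general twisted. The Verma modules $\bM(\lam)$ are then labelled by the weights $\lam$ of $\ag$ of level $k$, modulo the dot action of the Weyl group $W_J$ of $\fl$. We prove that for $k\neq -h\che$
\begin{equation}\label{eq:intro}
\dim\Hom_{\WW}(\bM(\lam),\bM(\mu))=
\begin{cases}
1&\text{if $w\circ\lam\preceq\mu$ for some $w\in W_J$},\\
0&\text{otherwise},
\end{cases}
\end{equation}
and that all non-zero homomorphisms are injective (Theorem \ref{Th:main}). Here $\preceq$ is the Kac--Kazhdan ordering. No integrality or regularity is assumed. In terms of double cosets, \eqref{eq:intro} is the conjectured rule (Corollary \ref{Co:bruhat}).

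The proof goes as follows. Reduction defines an exact functor $H$ from the category $\OO$ of $\ag$ to $\WW$-modules, which takes Verma modules to Verma modules. This produces the embeddings in \eqref{eq:intro}. The difficulty is to show that there are no other homomorphisms. We do so by proving that reduction commutes with restriction to $\fl$:
\begin{equation}\label{eq:intro2}
\Sing H(M)\cong \Wh(M^{\fu})
\end{equation}
for every $M$ in $\OO$ and every level (Theorem \ref{Th:sing}). Here $\Sing$ is the space of singular vectors, $\fu$ is the nilradical of the parabolic subalgebra of $\ag$ defined by $J$, and $\Wh$ is Kostant's functor of Whittaker coinvariants for $\fl$. Both sides of \eqref{eq:intro2} are left exact, so it is enough to compare them on coinduced modules, where the BRST complex can be computed. Soergel's description \cite{Soe90} of the antidominant projective $\fl$-module then turns a highest weight vector of $\WW$ into one of $\ag$.

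As an application of \eqref{eq:intro2} we show that every submodule of $\bM(\mu)$ is the reduction of a submodule of the affine Verma module (Theorem \ref{Th:submodules}). This gives the multiplicity part of the conjecture in the same generality. Together with Fiebig's equivalence \cite{Fie06} it also shows that the submodule lattice of $\bM(\mu)$ depends only on Coxeter group data (Theorem \ref{Th:lattice}). For finite $W$-algebras, the analogous structure theory is due to Mili\v{c}i\'c and Soergel \cite{MS97}, Backelin \cite{Bac97}, Brundan, Goodwin and Kleshchev \cite{BGK08}, and Losev \cite{Los12}.

\smallskip

In \S\ref{sec:affine} we prepare what we need on affine Verma modules and Whittaker coinvariants. In \S\ref{sec:W} we recall $W$-algebras and define their Verma modules. In \S\ref{sec:reduction} we construct the functor $H$ and prove its exactness. In \S\ref{sec:sing} we prove \eqref{eq:intro2}. The main results and their applications are in \S\ref{sec:main}.

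\section{Affine Verma modules and Whittaker coinvariants}\label{sec:affine}

\subsection{Notation}
Let $\g$ be a complex simple Lie algebra of rank $r$, with Cartan subalgebra $\h$, root lattice $Q$, dual Coxeter number $h\che$ and normalized invariant form $(\ |\ )$. Let $\ag=\g[t,t^{-1}]\oplus\C K$ and $\ah=\h\oplus\C K$. We write $\alpha_i$, $e_i$, $f_i$ ($i\in I=\{0,\dots,r\}$) for the simple roots and the Chevalley generators of $\ag$. A bar denotes the finite part of a root, or the value at $t=1$ of an element of $\ag/\C K$.

Let $\ah_k^*$ be the set of weights of level $k$. The affine Weyl group acts on it by $w\circ\lam=w(\lam+\rho)-\rho$. For $\lam\in\ah^*_k$ let $\Delta(\lam)$ be the set of real roots $\beta$ with $\langle\lam+\rho,\beta\che\rangle\in\Z$, and $W(\lam)$ the group generated by the corresponding reflections. Let $M(\lam)$ be the Verma module and $L(\lam)$ its simple quotient.

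Suppose that $k\ne -h\che$. After the derivation is adjoined to $\ah$, each $\lam\in\ah^*_k$ has a unique extension $\tilde\lam$ with $(\tilde\lam+\rho|\tilde\lam+\rho)=0$, and $\lam\mapsto\tilde\lam$ commutes with the dot action. By the Sugawara construction it makes no difference to the statements below whether the derivation is adjoined. Let $\preceq$ be the partial ordering of $\ah^*_k$ generated by
\[
s_\beta\circ\lam\preceq\lam\quad\text{for positive real roots $\beta$ with }
\langle\lam+\rho,\beta\che\rangle\in\Z_{>0}.
\]

\subsection{Homomorphisms between affine Verma modules}
The following is well known.

\begin{Th}\label{Th:KK}
Let $k\neq-h\che$ and $\lam,\mu\in\ah^*_k$.
\begin{enumerate}
\item $L(\lam)$ is a subquotient of $M(\mu)$ $\iff$ $\lam\preceq\mu$ $\iff$ $M(\lam)$ embeds in $M(\mu)$.
\item $\dim\Hom_{\ag}(M(\lam),M(\mu))\le1$, and non-zero homomorphisms are injective.
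\end{enumerate}
\end{Th}

\begin{proof}
Part (i) is proved in \cite{KK79}. We recall the proof of (ii), since it is needed for singular weights as well. Injectivity holds because enveloping algebras are domains.

Let $k+h\che\notin\Q_{>0}$. Then only finitely many weights are $\preceq\lam$, so $M(\lam)$ contains a simple Verma module $S$. The dimensions of the components of a Verma module in the principal grading grow subexponentially. Hence $M(\mu)$ cannot contain a direct sum of two Verma modules, and it has at most one simple submodule. Two homomorphisms $M(\lam)\to M(\mu)$ are therefore proportional on $S$, and so they are proportional by injectivity.

The case $k+h\che\in\Q_{>0}$ follows from the duality of Arkhipov and Soergel \cite[Theorem 2.1]{Soe98}, which gives
\[
\Hom_{\ag}(M(\lam),M(\mu))\cong\Hom_{\ag}(M(-2\rho-\mu),M(-2\rho-\lam)).\qedhere
\]
\end{proof}

\subsection{Parabolic gradings}
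From now on we fix a proper subset $J\subset I$. Grade $\ag=\bigoplus_{m\in\Z}\ag[m]$ by letting $\deg e_i=-\deg f_i$ be $0$ for $i\in J$ and $1$ for $i\notin J$. A root $\alpha+n\delta$ has degree $\alpha(\zeta)+nN$ for some fixed $\zeta\in\h$ and $N\in\Z_{>0}$. Put
\[
\fl=\ag[0],\quad \fu=\bigoplus_{m>0}\ag[m],\quad \fu_-=\bigoplus_{m<0}\ag[m],\quad
\fp=\fl\oplus\fu,\quad\fp_-=\fl\oplus\fu_-.
\]
The Lie algebra $\fl$ is finite-dimensional and reductive. Let $\Delta_J$ be its root system and $W_J$ its Weyl group. Evaluation at $t=1$ identifies $\fl/\C K$ with a subalgebra $\bar\fl\subset\g$, whose roots are those $\alpha$ with $\alpha(\zeta)\in N\Z$.

All modules over $\ag$ and $\fl$ are of level $k$. Let $\OO(\fl)$ be the BGG category of $\fl$, with Verma modules $M_\fl(\lam)$ and simple modules $L_\fl(\lam)$. Let $\OO$ be the category of graded $\ag$-modules $M=\bigoplus_{m\in\Z} M[m]$ such that $M[m]\in\OO(\fl)$ for all $m$ and $M[m]=0$ for $m\gg0$. It contains $M(\lam)$ and $L(\lam)$.

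We call $\lam$ {\em $J$-antidominant} if $\langle\lam+\rho,\beta\che\rangle\notin\Z_{>0}$ for all positive $\beta\in\Delta_J$. Denote by $A_J(\lam)$ the set of $J$-antidominant weights in $W_J\circ\lam$, and by $W_J(\lam)$ the Weyl group of $\Delta_J\cap\Delta(\lam)$.

\begin{Lem}\label{Lem:unique}
Let $k\ne-h\che$ and $\lam,\mu\in\ah^*_k$.
\begin{enumerate}
\item If $w\in W_J$ and both $\lam$ and $w\circ\lam$ lie in $W(\mu)\circ\mu$, then $w\in W_J(\mu)$.
\item There is at most one $\lam'\in A_J(\lam)$ with $\lam'\preceq\mu$. It exists if and only if $w\circ\lam\preceq\mu$ for some $w\in W_J$.
\end{enumerate}
\end{Lem}

\begin{proof}
(i) The difference $w\circ\tilde\lam-\tilde\lam$ lies in the affine root lattice and in $\C\Delta_J$, hence in $\Z\Delta_J$. By \cite[Theorem 3.4]{Hum08} this means that $w\in W_J(\lam)=W_J(\mu)$.

(ii) By (i) two such weights lie in one orbit of their integral Weyl group in $\fl$. Such an orbit has exactly one antidominant element \cite[\S3.5]{Hum08}. This element is $\preceq$ every element of the orbit, which gives the second assertion.
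\end{proof}

\subsection{Whittaker coinvariants}\label{subsec:Wh}
Put $f=\sum_{j\in J}\bar e_j$, a principal nilpotent element of $\bar\fl$. Complete it to an $\mathfrak{sl}_2$-triple $(e,2x,f)$ in $\bar\fl$ with $x\in\h$, so that $\bar\alpha_j(x)=-1$ for $j\in J$. Let $\g=\bigoplus_{i\in\frac12\Z}\g_i$ be the eigenspace decomposition of $\ad x$. The eigenvalues on $\bar\fl$ are integers.

Write $\fl=\fn\oplus\fb$, where $\fn$ is generated by the $f_j$, $j\in J$, and $\fb$ is the Borel subalgebra containing $\ah$ and the $e_j$. Define a non-degenerate character of $\fn$ by $\chi(u)=(f|\bar u)$. For an $\fl$-module $E$ set
\[
\Wh(E)=H_0(\fn,E\otimes\C_\chi).
\]
This is a module over the center $Z$ of $U=U(\fl)/(K-k)$. Let $\gamma_\lam$ be the character by which $Z$ acts on $M_\fl(\lam)$. Every character of $Z$ is of this form, and $\gamma_\lam=\gamma_\mu$ if and only if $\mu\in W_J\circ\lam$.

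We have $\Wh(U)\cong U(\fb)/(K-k)$. The {\em Kazhdan filtration} on this space gives degree $1+i$ to an element of $\fb$ of $\ad x$-eigenvalue $-i$. Its associated graded space is $S(\bar\fb)$.

\begin{Th}[\cite{Kos78}, see also {\cite{Bac97} and \cite[\S2]{Ara07}}]\label{Th:Kostant}
\leavevmode
\begin{enumerate}
\item $H_i(\fn,E\otimes\C_\chi)=0$ for $i>0$ and $E\in\OO(\fl)$.
\item $\dim\Wh(M_\fl(\lam))=1$. We have $\Wh(L_\fl(\lam))\ne0$ if and only if $\lam$ is $J$-antidominant, in which case $L_\fl(\lam)=M_\fl(\lam)$.
\item $Z$ is the endomorphism algebra of the right $U$-module $\Wh(U)$. If $Z$ is regarded as a subspace of $\Wh(U)$, the projection $\bar\fb\to\bar\fl^f$ along $\bar\fb\cap[e,\bar\fl]$ induces an isomorphism $\gr Z\isomap S(\bar\fl^f)$.
\end{enumerate}
\end{Th}

\begin{Lem}\label{Lem:socle}
Let $E\in\OO(\fl)$, and suppose that $\Wh(E')\neq0$ for every simple submodule $E'$ of $E$. Then evaluation at the highest weight vectors gives an isomorphism
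\[
\bigoplus_{\lam'\in A_J(\lam)}\Hom_\fl(M_\fl(\lam'),E)\isomap
\{v\in\Wh(E);\ zv=\gamma_\lam(z)v\text{ for all }z\in Z\}.
\]
\end{Lem}

\begin{proof}
The blocks of $\OO(\fl)$ with central character $\gamma_\lam$ are indexed by $A_J(\lam)$. We may assume that $E$ lies in the block of $L=M_\fl(\lam')$, $\lam'\in A_J(\lam)$. Let $P$ be the projective cover of $L$. By Theorem \ref{Th:Kostant} the functor $\Wh$ is exact on this block, takes $L$ to $\C$, and kills the other simple modules. Hence it is isomorphic to $\Hom_\fl(P,?)$. The isomorphism respects the action of $Z$ by naturality, and the map in question becomes the injection $\Hom_\fl(L,E)\to\Hom_\fl(P,E)$.

Let $\phi:P\to E$ be a non-zero eigenvector of $Z$, with image $E''$. The map $Z\to\End_\fl(P)$ is surjective by the Endomorphismensatz of \cite{Soe90}. Therefore
\[
\Hom_\fl(P,E'')=\phi\circ\End_\fl(P)=\C\phi,
\]
that is, $[E'':L]=1$. The head of $E''$ is $L$, and by hypothesis $L$ is also a submodule of $E''$. Hence $E''=L$, and $\phi$ factors through $L$.
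\end{proof}

\section{$W$-algebras and their Verma modules}\label{sec:W}

\subsection{The BRST complex}\label{subsec:BRST}
Let $u_\alpha$ be root vectors of $\g$, with structure constants $c_{\alpha\beta}^{\gamma}$. Let $C$ be the tensor product of the universal affine vertex algebra $V^k(\g)$ with the {\em ghost algebra}. The latter is generated by odd fields $\varphi_\alpha,\varphi^\alpha$ for $\alpha(x)>0$ and even fields $\Phi_\alpha$ for $\alpha(x)=\frac12$, whose non-trivial singular products are
\[
{\varphi_\alpha}_{(0)}\varphi^\beta=\delta_{\alpha\beta},\qquad
{\Phi_\alpha}_{(0)}\Phi_\beta=(f|[u_\alpha,u_\beta]).
\]
Put $\Phi_\alpha=0$ for $\alpha(x)>\frac12$, and let $d=\mathsf{Q}_{(0)}$, where
\[
\mathsf{Q}=\sum_{\alpha}\bigl(u_\alpha+\Phi_\alpha+(f|u_\alpha)\bigr)\varphi^\alpha
-\frac12\sum_{\alpha,\beta,\gamma}c_{\alpha\beta}^\gamma:\!\varphi_\gamma\varphi^\alpha\varphi^\beta\!:.
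\]
Then $\mathsf{Q}_{(n)}\mathsf{Q}=0$ for $n\geq 0$, and $\WW=\WW^k(\g,f)=H^0(C,d)$ \cite{KRW03}.

We use two gradings of $C$, both preserved by $d$. The {\em weight} $\Delta$ is $1-i$ on $\g_i$, and is $1-\alpha(x)$, $\alpha(x)$, $\frac12$ on $\varphi_\alpha$, $\varphi^\alpha$, $\Phi_\alpha$. The {\em charge} takes values in $Q/\sum_{j\in J}\Z\bar\alpha_j$. It is $\alpha$ on $u_\alpha,\varphi_\alpha,\Phi_\alpha$, it is $-\alpha$ on $\varphi^\alpha$, and it is $0$ on $\h$. Homogeneous will mean homogeneous for weight, charge and parity.

We need the following facts from \cite[\S2 and Theorem 4.1]{KW04}. For $a\in\g$ there is an element $J^a\in C$, equal to $a$ plus a bilinear expression in the $\varphi_\alpha$ and $\varphi^\beta$, with these properties.
\begin{enumerate}
\item[(a)] $d\varphi_\alpha-u_\alpha$ lies in the ghost algebra. The elements $\varphi_\alpha$, $d\varphi_\alpha$ span a Lie superalgebra under the $0$-th product, and their higher products vanish.
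\item[(b)] The elements $J^b$ ($b$ in a homogeneous basis of $\g_{\le0}$), $\varphi^\alpha$ and $\Phi_\alpha$ strongly generate a vertex subalgebra $C^-$ which is stable under $d$. We call them the {\em standard generators}. Their weights are positive.
\item[(c)] Modulo derivatives and normally ordered products of two or more factors,
\[
dJ^b\equiv\pm\sum_\alpha([f,b]|u_\alpha)\varphi^\alpha,\qquad
d\Phi_\alpha\equiv\pm\sum_\beta(f|[u_\alpha,u_\beta])\varphi^\beta.
\]
\item[(d)] For $a$ in a homogeneous basis of $\g^f$ there is a homogeneous cocycle $W^a$ with $W^a\equiv J^a$ in the same sense. It lies in the subalgebra generated by the $J^b$, $b\in \g_{\le0}$, and the $\Phi_\alpha$. The $W^a$ strongly generate a subalgebra of $C^-$ which is identified with $\WW$.
\end{enumerate}

\subsection{Twisted modules}
Fix a rational coweight $\eta\in\h$ such that
\begin{equation}\label{eq:eta}
\bar\alpha_j(\eta)=-1+\delta_{j,0}\qquad(j\in J).
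\end{equation}
Let $\sigma$ be the automorphism of $C$ of finite order defined by $\eta$, with the convention that in a $\sigma$-twisted module an element $a$ of charge $\alpha$ has modes $a_{(s)}$, $s\in\Z-\alpha(\eta)$. {\em Modules over $C$ and its subalgebras are understood to be $\sigma$-twisted.} If $\eta$ is an integral coweight, they are untwisted.

The element $\xi=N(\eta-x)+\zeta$ is killed by all $\bar\alpha_j$, $j\in J$. For homogeneous $a$ of weight $\Delta_a$ and charge $\alpha$ we relabel the modes by
\[
a[m]=a_{(s)},\qquad m=N(s+1-\Delta_a)+\alpha(\xi),
\]
and call $m$ the {\em degree} of the mode. The degrees run through $\alpha(\zeta)+N\Z$, and we set $a[m]=0$ for other integers $m$. In particular $W^a$ has a mode of degree $0$ exactly when $a\in\bar\fl^f$.

The Borcherds identity for twisted modules (see \cite{KW05}) shows that the supercommutator $[a[m],b[m']]$ is a finite linear combination of modes of elements of weight at most $\Delta_a+\Delta_b-1$. It also shows that, modulo such modes,
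\begin{equation}\label{eq:nop}
(:\!ab\!:)[m]\equiv\sum_{m'<0}a[m']\,b[m-m']\pm\sum_{m'\ge0}b[m-m']\,a[m'].
\end{equation}

Let $A\subset C$ be a vertex subalgebra strongly generated by homogeneous elements $b_i$ of positive weights. Let $X$ be an $A$-module generated by a subspace $T$ such that $b_i[m]T=0$ for $m>0$ and $b_i[0]T\subset T$. For $p\in\frac12\Z_{\ge0}$ let $F_pX$ be the span of the vectors
\[
a_1[m_1]\cdots a_n[m_n]v,\qquad a_i\in A,\quad v\in T,\quad \Delta_{a_1}+\dots+\Delta_{a_n}\le p.
\]
A mode $a[m]$ induces a map $\gr_pX\to\gr_{p+\Delta_a}X$, its {\em symbol}. By an {\em ordered monomial} we mean a product of modes in a fixed order, with no odd mode repeated.

\begin{Lem}\label{Lem:filtration}
\leavevmode
\begin{enumerate}
\item Symbols supercommute. The symbol of $(\partial a)[m]$ is zero, and that of $(:\!ab\!:)[m]$ is the sum over $m'$ of the products of the symbols of $a[m']$ and $b[m-m']$.
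\item The symbol of $b_i[m]$ is zero for $m\ge0$.
\item $F_pX$ is spanned by the ordered monomials of total weight at most $p$ in the $b_i[m]$, $m<0$, applied to $T$.
\end{enumerate}
\end{Lem}

\begin{proof}
Part (i) follows from the two formulas above and the fact that $(\partial a)[m]$ is a multiple of $a[m]$. By (i), $\gr X$ is generated from $\gr_0X=T$ by the symbols of the $b_i[m]$. Those with $m\geq0$ kill $T$ because $\Delta_{b_i}>0$, so they vanish by supercommutativity. This gives (ii), and (iii) follows by induction on $p$.
\end{proof}

\subsection{Verma modules}
For a $\WW$-module $X$ set
\[
\Sing X=\{v\in X;\ W^a[m]v=0\text{ for all $a$ and all }m>0\}.
\]
A {\em highest weight vector} is a common eigenvector in $\Sing X$ of the operators $W^a[0]$, $a\in\bar\fl^f$. The collection of the $r$ eigenvalues is its {\em highest weight}. As in \cite{KW04,KW05}, a module is a {\em Verma module} if it has a highest weight vector $v$ such that the ordered monomials in the $W^a[m]$, $m<0$, applied to $v$ form a basis.

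A Verma module $\bM$ has the expected universal property. Indeed, let $v'\in X$ be a highest weight vector of the same highest weight. By Lemma \ref{Lem:filtration} (iii), the submodule of $\bM\oplus X$ generated by $(v,v')$ projects isomorphically onto $\bM$. So it is the graph of a homomorphism $\bM\to X$ sending $v$ to $v'$. The existence of Verma modules will be seen in Proposition \ref{Pro:Verma}.

\begin{Rem}
Different choices of $(J,\eta)$ with conjugate $f$ give different sectors and triangular decompositions of the same $W$-algebra. The choice $J=I\setminus\{0\}$ gives the principal $W$-algebra as in \cite{Ara07}, and $J=\{0\}$, $\eta=0$ gives the minimal one as in \cite{Ara05}.

If $f$ is principal in a Levi subalgebra, the usual untwisted Verma modules of positive energy always occur. To obtain them, add to $x$ a small generic rational element of $\h^f$, move the sum into the fundamental alcove by the affine Weyl group, and let $J$ be the set of walls containing it. Subsets with $0\notin J$ give the Ramond sector, up to a spectral flow.

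For an example which is not of Levi type, let $\g=G_2$ and let $J$ be of type $A_2$. Then $f$ is subregular and $\sigma$ has order $3$.
\end{Rem}

\section{The reduction functor}\label{sec:reduction}
In this section and the next the level $k$ is arbitrary.

\subsection{Definition}
Let $M$ be a graded $\ag$-module with degrees bounded above. It becomes a $\sigma$-twisted $V^k(\g)$-module through the fields
\[
u_\alpha(z)=\sum_{n}(u_\alpha t^n)z^{-n-1+\alpha(\eta)},\qquad
h(z)=\sum_n(ht^n)z^{-n-1}+k(\eta|h)z^{-1}\quad(h\in\h).
\]
For $a\in\g$ the mode $a[m]$ acts as an element of $\ag[m]$. Condition \eqref{eq:eta} says that $f_j$ is the $(-1)$-st mode of $\bar f_j$ for $j\in J$.

The $\Phi_\alpha$ have no modes of degree $0$. The modes $\varphi_\alpha[0]$ and $\varphi^\alpha[0]$ generate the Clifford algebra of $\fn\oplus\fn^*$, which acts on $\bigwedge\fn$ by multiplication and contraction. Let $\FF$ be the Fock module of the ghost algebra induced from $\bigwedge\fn$, on which the modes of positive degree act as zero. We place $\bigwedge^i\fn$ in degree $0$ and in cohomological degree $-i$.

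The $C$-module $C(M)=M\otimes\FF$ is graded with degrees bounded above, and $a[m]$ acts on it with degree $m$. The operator $d=\mathsf{Q}[0]$ satisfies $d^2=0$ and $[d,a[m]]=(da)[m]$. Hence
\[
H^i(M)=H^i(C(M),d)
\]
is a graded $\WW$-module. This is a form of the twisted reduction of \cite{KW05}. For principal $f$ it is the ``$-$''-reduction of \cite{FKW92}.

For an $\fl$-module $E$ let $T(E)=E\otimes\bigwedge\fn$ be the Chevalley--Eilenberg complex with
\[
H^{-i}(T(E))=H_i(\fn,E\otimes\C_\chi).
\]
The factors in each term of $\mathsf{Q}$ supercommute, so only products of modes of degree $0$ contribute to the action of $d$ on $M^\fu\otimes\bigwedge\fn$. Therefore
\begin{equation}\label{eq:subcomplex}
T(M^\fu)\text{ is a subcomplex of }C(M).
\end{equation}

\subsection{Induced and coinduced modules}
For a graded $\fp$-module $E$ put $\Ind E=U(\ag)\otimes_{U(\fp)}E$. For a graded $\fp_-$-module $E$ let $\Coind E$ be the span of the homogeneous maps in $\Hom_{U(\fp_-)}(U(\ag),E)$. An $\fl$-module is regarded as a module over $\fp$ or $\fp_-$ concentrated in one degree. Let $S_-$ (resp.\ $S_+$) be the vector space whose basis is the set of ordered monomials in the $W^a[m]$ with $m<0$ (resp.\ $m>0$). A star denotes the graded dual, on which modes act from the right.

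\begin{Pro}\label{Pro:induced}
For any $\fl$-module $E$ and any $i$, the action of $\WW$ gives isomorphisms
\begin{enumerate}
\item $S_-\otimes H^i(T(E))\isomap H^i(\Ind E)$,
\item $H^i(T(E))^*\otimes S_+\isomap H^i(\Coind E)^*$.
\end{enumerate}
\end{Pro}

\begin{proof}
(i) The top degree component of $C(\Ind E)$ is $T=T(E)$. Let $X$ be the $C^-$-submodule generated by $T$. It is a subcomplex by (b) of \S\ref{subsec:BRST}.

First we show that $X\hookrightarrow C(\Ind E)$ is a quasi-isomorphism, following the method of \cite{dBT94,KW04}. Filter $C(\Ind E)=U(\fu_-)\otimes E\otimes\FF$ by the PBW filtration of $U(\fu_-)$. The modes $(d\varphi_\alpha)[m]$ and $J^b[m]$ differ from $u_\alpha[m]$ and $b[m]$ by operators acting on $\FF$ alone. So for $m<0$ they act on the associated graded space as multiplication by the elements of a basis of $\fu_-$. Hence $C(\Ind E)$ has a basis consisting of the vectors $pp'v$, where
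\begin{itemize}
\item $p$ is an ordered monomial in the $\varphi_\alpha[m]$ and $(d\varphi_\alpha)[m]$ with $m<0$,
\item $p'$ is an ordered monomial in the negative degree modes of the standard generators of $C^-$,
\item $v$ runs through a basis of $T$.
\end{itemize}
By Lemma \ref{Lem:filtration} (iii) the vectors $p'v$ form a basis of $X$. By (a) the modes occurring in $p$ span a differential graded Lie algebra $\fa$, which is acyclic. Thus the action map is an isomorphism of complexes $U(\fa)\otimes X\isomap C(\Ind E)$. The claim follows since $H^\bullet(U(\fa))=\C$.

Next we compute the cohomology of $X$. By the above basis and Lemma \ref{Lem:filtration} we have $\gr X=R\otimes T$, where $R$ is the free supercommutative algebra on the negative degree modes of the standard generators.

Let $Y$ consist of the $\Phi_\alpha$ and of the $J^b$ with $b$ in a homogeneous basis of $[e,\g_{\le-1}]$. We have $\g_{\le0}=\g^f\oplus[e,\g_{\le-1}]$, the map $\ad f:[e,\g_{\le-1}]\to\g_{\le-1}$ is bijective, and the form $(f|[\ ,\ ])$ is non-degenerate on $\g_{1/2}$. So by (c) and (d) the linear parts of the elements
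\begin{equation}\label{eq:new}
W^a,\qquad y,\qquad dy\qquad(y\in Y)
\end{equation}
form a homogeneous basis of the span of the standard generators. Let $c$ be one of these elements and $m<0$. By Lemma \ref{Lem:filtration} the symbol of $c[m]$ is the mode of degree $m$ of the linear part of $c$, plus a polynomial in the negative degree modes of standard generators of smaller weight. By induction on the weight, the symbols of these $c[m]$ generate $R$ freely.

The differential preserves the filtration of $X$. On $\gr X=R\otimes T$ it is the sum of the differential of $T$ and the derivation of $R$ given by
\[
y[m]\mapsto(dy)[m],\qquad (dy)[m]\mapsto0,\qquad W^a[m]\mapsto0.
\]
The cohomology of $R$ is therefore the polynomial algebra in the $W^a[m]$, $m<0$. Hence the map of filtered complexes $S_-\otimes T\to X$ is a quasi-isomorphism on associated graded spaces. The filtrations are finite in each degree, which proves (i).

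(ii) The right $\ag$-module $(\Coind E)^*$ is $E^*\otimes U(\fu)$. The ghost modes of positive degree pair non-degenerately with those of negative degree, so they generate $\FF^*$ freely from $(\bigwedge\fn)^*$. The subspace $T(E)^*$ of $C(\Coind E)^*$ is killed by all modes of negative degree. The sums in \eqref{eq:nop} are finite on each vector of $C(\Coind E)^*$, because the left factor has very negative degree in all but finitely many terms. Hence Lemma \ref{Lem:filtration} and the proof of (i) apply to $C(\Coind E)^*$, with left and right, and positive and negative degrees, interchanged. This gives (ii), since cohomology commutes with graded duals.
\end{proof}

\subsection{Highest weights}
By Proposition \ref{Pro:induced} the top degree component of $H^0(\Ind E)$ is $\Wh(E)$.

\begin{Lem}\label{Lem:zero-modes}
There are free generators $z_a$ of the polynomial algebra $Z$, indexed by the basis of $\bar\fl^f$, such that $W^a[0]$ acts on $\Wh(E)$ as $z_a$ for every $\fl$-module $E$.
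\end{Lem}

\begin{proof}
The action of $W^a[0]$ is natural in $E$. For $E=U$ it is given by an element $z_a\in Z$ by Theorem \ref{Th:Kostant} (iii). Every vector of a module $E$ is the image of $1$ under a map $U\to E$, so $W^a[0]$ acts as $z_a$ for all $E$.

Let $c$ be a homogeneous element of the subalgebra generated by the $J^b$, $b\in\g_{\le0}$, and the $\Phi_\alpha$. Let $o(c)$ be the action of $c[0]$ on $U\otimes 1\subset T(U)$. For $b\in\fb$ the operator $o(J^{\bar b})$ is left multiplication by $b$, up to an additive constant. The remaining generators have no mode of degree $0$. By \eqref{eq:nop} we have $o(:\!cc'\!:)=o(c')o(c)$ modulo operators $o(c'')$ with $c''$ of smaller weight. By induction $o(c)$ is left multiplication by an element of $U(\fb)$ of Kazhdan degree at most $\Delta_c$, whose class in $S(\bar\fb)$ is multiplicative in $c$ and vanishes on derivatives.

By (d) the class of $z_a$ in $S(\bar\fb)$ is therefore $a$ plus terms of polynomial degree at least two. The assertion follows from Theorem \ref{Th:Kostant} (iii).
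\end{proof}

We identify highest weights with characters of $Z$ by means of the $z_a$. Proposition \ref{Pro:induced} (i) for $E=M_\fl(\lam)$ now gives the following.

\begin{Pro}\label{Pro:Verma}
For $\lam\in\ah_k^*$ the $\WW$-module $\bM(\lam):=H^0(M(\lam))$ is the Verma module of highest weight $\gamma_\lam$. Every Verma module is of this form, and $\bM(w\circ\lam)\cong\bM(\lam)$ for $w\in W_J$.
\end{Pro}

\subsection{Vanishing}
The next argument is that of \cite{Ara05,Ara07}.

\begin{Th}\label{Th:exact}
$H^i(M)=0$ for all $i\ne0$ and $M\in\OO$. In particular $H:=H^0$ is an exact functor on $\OO$.
\end{Th}

\begin{proof}
Regard $M$ as a module over $\fp$ and over $\fp_-$. The modules $\Ind M$ and $\Coind M$ belong to $\OO$. They have filtrations, finite in each degree, with successive quotients $\Ind M[j]$ and $\Coind M[j]$ respectively. So their cohomology vanishes for $i\ne0$ by Proposition \ref{Pro:induced} and Theorem \ref{Th:Kostant} (i).

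The canonical surjection $\Ind M\to M$ is bijective in the top degree. Its kernel $M'$ therefore has smaller top degree, and $H^i(M)\cong H^{i+1}(M')$ for $i>0$. Repeating this, we see that $H^i(M)$ vanishes in every degree for $i>0$. For $i<0$ we use the cokernel of the canonical injection $M\to\Coind M$ in the same way.
\end{proof}

\section{Singular vectors}\label{sec:sing}

\subsection{Reduction and restriction to $\fl$}
Let $M\in\OO$. By \eqref{eq:subcomplex} we have a natural map $\Wh(M^\fu)\to H(M)$. In degree $j$ it is the top component of the map $H(\Ind M^\fu[j])\to H(M)$. Hence it defines a natural map
\[
\iota_M:\Wh(M^\fu)\to\Sing H(M),
\]
which intertwines $z_a$ with $W^a[0]$.

\begin{Th}\label{Th:sing}
The map $\iota_M$ is an isomorphism for every $M\in\OO$.
\end{Th}

\begin{proof}
Both $M\mapsto\Wh(M^\fu)$ and $M\mapsto\Sing H(M)$ are left exact functors to graded vector spaces, by Theorems \ref{Th:Kostant} (i) and \ref{Th:exact}.

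First let $M=\Coind E$ with $E\in\OO(\fl)$, so that $M^\fu=E$. By Proposition \ref{Pro:induced} (ii), a singular vector of $H(M)$ below the top degree is killed by all of $H(M)^*$, and so it is zero. Thus $\Sing H(M)=\Wh(E)$ and $\iota_M$ is bijective.

Next let $M$ be arbitrary, and put $M_j=\Coind\bigl(\bigoplus_{m\le j}M[m]\bigr)$. We have exact sequences
\[
0\to M_{j-1}\to M_j\to\Coind M[j]\to0.
\]
They remain exact after taking $\fu$-invariants, since $M_j^\fu\cong\bigoplus_{m\le j}M[m]$. So $\iota$ maps the first of the exact sequences
\begin{gather*}
0\to\Wh(M_{j-1}^\fu)\to\Wh(M_j^\fu)\to\Wh(M[j])\to0,\\
0\to\Sing H(M_{j-1})\to\Sing H(M_j)\to\Sing H(\Coind M[j])
\end{gather*}
to the second, and it is bijective on the third terms. Fix a degree $m$. If $\iota_{M_{j-1}}$ is bijective in degree $m$, it follows that $\iota_{M_j}$ is as well. For $j<m$ both sides vanish in degree $m$, and $M_j=\Coind M$ for $j\gg0$. Hence $\iota_{\Coind M}$ is bijective.

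Finally, let $M'$ be the cokernel of $M\to\Coind M$. Then
\[
0\to M\to\Coind M\to\Coind M'
\]
is exact, and the theorem follows by left exactness.
\end{proof}

\subsection{Simple modules and maps from Verma modules}
Note that every non-zero submodule $X$ of $H(M)$ meets $\Sing H(M)$ non-trivially. Indeed, a non-zero vector of $X$ whose lowest homogeneous component has the largest possible degree is singular.

\begin{Co}\label{Co:simple}
If $\lam$ is $J$-antidominant, then $H(L(\lam))$ is a simple quotient of $\bM(\lam)$. Otherwise $H(L(\lam))=0$.
\end{Co}

\begin{proof}
The module $H(L(\lam))$ is a quotient of $\bM(\lam)$, so it is generated by its top component $\Wh(L_\fl(\lam))$. Since $L(\lam)^\fu=L_\fl(\lam)$, it has no other singular vectors by Theorem \ref{Th:sing}. Now apply Theorem \ref{Th:Kostant} (ii).
\end{proof}

We write $\bL(\lam)$ for the graded simple quotient of $\bM(\lam)$. Thus $\bL(\lam)=H(L(\lam'))$ for any $\lam'\in A_J(\lam)$.

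\begin{Pro}\label{Pro:hom}
Let $M\in\OO$, and suppose that $H(M')\ne0$ for every non-zero graded submodule $M'$ of $M$. Then $H$ induces an isomorphism
\[
\bigoplus_{\lam'\in A_J(\lam)}\Hom_{\ag}(M(\lam'),M)\isomap\Hom_\WW(\bM(\lam),H(M)).
\]
\end{Pro}

\begin{proof}
By the universal property and Theorem \ref{Th:sing}, the right-hand side is the $\gamma_\lam$-eigenspace of $Z$ in $\Wh(M^\fu)$. Let $E'$ be a simple $\fl$-submodule of some $M^\fu[j]$. The $\ag$-submodule it generates is a quotient of $\Ind E'$, so $H(\Ind E')\neq0$. Hence $\Wh(E')\ne0$ by Proposition \ref{Pro:induced} (i). Thus Lemma \ref{Lem:socle} applies to each $M^\fu[j]$. It remains to note that $\Hom_\fl(M_\fl(\lam'),M^\fu)=\Hom_{\ag}(M(\lam'),M)$.
\end{proof}

\section{The structure of Verma modules at non-critical levels}\label{sec:main}
In this section $k\neq-h\che$. All submodules of $M(\mu)$ are then graded.

\subsection{Homomorphisms between Verma modules}

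\begin{Th}\label{Th:main}
Let $\lam,\mu\in\ah^*_k$. Then
\[
\dim\Hom_{\WW}(\bM(\lam),\bM(\mu))=
\begin{cases}
1&\text{if $w\circ\lam\preceq\mu$ for some $w\in W_J$},\\
0&\text{otherwise}.
\end{cases}
\]
Every non-zero homomorphism is injective, and is the reduction of an embedding $M(\lam')\hookrightarrow M(\mu)$ with $\lam'\in A_J(\lam)$.
\end{Th}

\begin{proof}
A non-zero submodule of $M(\mu)$ contains a Verma module, so it is not killed by $H$. Hence Proposition \ref{Pro:hom} gives
\[
\Hom_{\WW}(\bM(\lam),\bM(\mu))\cong\bigoplus_{\lam'\in A_J(\lam)}\Hom_{\ag}(M(\lam'),M(\mu)).
\]
The dimension is given by Theorem \ref{Th:KK} and Lemma \ref{Lem:unique} (ii). Injectivity follows from Theorem \ref{Th:exact}.
\end{proof}

We now restate this in the form predicted in \cite{dVvD96}. Recall the following facts (see \cite{KT00}). The orbit $W(\mu)\circ\mu$ contains a weight $\nu$ which is {\em dominant} or {\em antidominant}. This means that the numbers $\langle\nu+\rho,\beta\che\rangle$, for $\beta\in\Delta(\nu)$ positive, are all $\ge0$ or all $\le0$. The group $W(\nu)$ is a Coxeter group, and the stabilizer $W_\nu\subset W(\nu)$ of $\nu$ is a finite standard parabolic subgroup. For dominant $\nu$ we have $y\circ\nu\preceq y'\circ\nu$ if and only if $yW_\nu\ge y'W_\nu$ in the Bruhat ordering. For antidominant $\nu$ the last inequality is reversed.

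The subgroup $W_J(\nu)$ is standard parabolic too, since $\Delta_J\cap\Delta(\nu)$ consists of the roots of degree $0$ in $\Delta(\nu)$. For $y\in W(\nu)$ put $[y]=W_J(\nu)\,y\,W_\nu$. Write $[y]\ge[y']$ if some element of $[y]$ is greater than or equal to some element of $[y']$.

\begin{Co}\label{Co:bruhat}
Let $\nu$ be dominant (resp.\ antidominant) and $y'\in W(\nu)$. The Verma submodules of $\bM(y'\circ\nu)$ are the modules $\bM(y\circ\nu)$, one for each double coset $[y]\ge[y']$ (resp.\ $[y]\le[y']$).
\end{Co}

\begin{proof}
By Lemma \ref{Lem:unique} (i), the highest weight $\gamma_{y\circ\nu}$ determines $[y]$ and is determined by it. Now apply Theorem \ref{Th:main}, in which $\mu$ may be taken to be $y''\circ\nu$ for any $y''\in[y']$.
\end{proof}

The next duality is due to Feigin and Fuchs \cite{FF84} for the Virasoro algebra and to Dhillon \cite{Dhi21} for principal $W$-algebras.

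\begin{Co}
The $\WW^k(\g,f)$-module $\bM(\lam)$ embeds in $\bM(\mu)$ if and only if the $\WW^{-k-2h\che}(\g,f)$-module $\bM(-2\rho-\mu)$ embeds in $\bM(-2\rho-\lam)$.
\end{Co}

\begin{proof}
We have $w\circ\lam\preceq\mu$ if and only if $-2\rho-\mu\preceq w\circ(-2\rho-\lam)$. The assertion follows from Theorem \ref{Th:main}, since $\bM(w\circ(-2\rho-\lam))\cong\bM(-2\rho-\lam)$ for $w\in W_J$.
\end{proof}

\subsection{Submodules and multiplicities}

\begin{Th}\label{Th:submodules}
Every submodule of $\bM(\mu)$ is of the form $H(M')$ for a submodule $M'$ of $M(\mu)$.
\end{Th}

\begin{proof}
Let $X\subset\bM(\mu)$ be a submodule, and let $M_X$ be the sum of all submodules $M'\subset M(\mu)$ with $H(M')\subset X$. In each degree this sum reduces to a finite one, so $H(M_X)\subset X$ by exactness. Put $M=M(\mu)/M_X$ and $\bar X=X/H(M_X)\subset H(M)$. By construction
\begin{equation}\label{eq:maximal}
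H(M')\not\subset\bar X\quad\text{for every non-zero submodule }M'\subset M.
\end{equation}
In particular $M$ satisfies the hypothesis of Proposition \ref{Pro:hom}.

Suppose that $\bar X\ne0$. Then $\bar X\cap\Sing H(M)\ne0$. By Theorem \ref{Th:sing} this is a locally finite $Z$-module, so it contains a highest weight vector $v$, say of highest weight $\gamma_\lam$. By Theorem \ref{Th:KK} (i) and Lemma \ref{Lem:unique} (ii), at most one $\lam'\in A_J(\lam)$ admits a non-zero map $M(\lam')\to M$. So by Proposition \ref{Pro:hom} the submodule generated by $v$ is $H(M')$, where $M'$ is the image of such a map. This contradicts \eqref{eq:maximal}.
\end{proof}

For a simple module $L$ let $[X:L]$ be the supremum, over all finite filtrations of $X$, of the number of successive quotients isomorphic to $L$.

\begin{Co}\label{Co:mult}
$\bL(\lam)$ is a subquotient of $\bM(\mu)$ if and only if $\bM(\lam)$ embeds in $\bM(\mu)$. In that case
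\[
[\bM(\mu):\bL(\lam)]=[M(\mu):L(\lam')],
\]
where $\lam'$ is the unique element of $A_J(\lam)$ with $\lam'\preceq\mu$.
\end{Co}

\begin{proof}
The assignment $X\mapsto M_X$ in the preceding proof preserves inclusions, so it lifts filtrations of $\bM(\mu)$ to filtrations of $M(\mu)$. Suppose that $X'/X\cong\bL(\lam)$. By \eqref{eq:maximal}, Proposition \ref{Pro:hom} applies to $M_{X'}/M_X$. Hence this module has a subquotient $L(\lam')$ with $\lam'\in A_J(\lam)$, and $\lam'\preceq\mu$. This gives the embedding and the inequality $\le$. The converse and the inequality $\ge$ follow from Theorems \ref{Th:main} and \ref{Th:exact} and Corollary \ref{Co:simple}.
\end{proof}

The numbers $[M(\mu):L(\lam')]$ are given in terms of Kazhdan--Lusztig polynomials by \cite{KT00}. So Corollary \ref{Co:mult} is the multiplicity statement of \cite{dVvD96}.

\subsection{Dependence on Coxeter group data}
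Let $(\g',k',J',\eta')$ be a second set of data, with $k'$ non-critical, and mark the objects attached to it with a prime.

\begin{Th}\label{Th:lattice}
Let $\nu$ and $\nu'$ be both dominant or both antidominant. Suppose that $\phi:W(\nu)\isomap W'(\nu')$ is an isomorphism of Coxeter systems with $\phi(W_\nu)=W'_{\nu'}$ and $\phi(W_J(\nu))=W'_{J'}(\nu')$. Then for every $y\in W(\nu)$ the submodule lattices of $\bM(y\circ\nu)$ and $\bM'(\phi(y)\circ\nu')$ are isomorphic.
\end{Th}

\begin{proof}
By \cite[Theorem 11]{Fie06} the blocks of the categories $\OO$ of $\ag$ and $\ag'$ containing $M(\nu)$ and $M'(\nu')$ are equivalent. The equivalence matches the Verma modules, and the simple modules, labelled by $z\circ\nu$ and $\phi(z)\circ\nu'$. So it identifies the submodule lattices of $M(y\circ\nu)$ and $M'(\phi(y)\circ\nu')$.

By Theorem \ref{Th:submodules}, $H$ maps the submodule lattice of $M(y\circ\nu)$ onto that of $\bM(y\circ\nu)$. By exactness and Corollary \ref{Co:simple}, we have $H(M_1)\subset H(M_2)$ if and only if $(M_1+M_2)/M_2$ has no subquotient $L(z\circ\nu)$ with $z\circ\nu$ $J$-antidominant. The weight $z\circ\nu$ is $J$-antidominant exactly when it is minimal for $\preceq$ in its $W_J(\nu)$-orbit. This is a condition on the Bruhat ordering of $W(\nu)/W_\nu$, so it is preserved by $\phi$.
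\end{proof}

\end{document}
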